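\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{coro}[te]{Corollary}
\newtheorem{prop}[te]{Proposition}
\newtheorem{lem}[te]{Lemma}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\PP{{\mathbb P}}
\def\HH{{\mathbf H}}
\def\II{{\mathbf I}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cP{{\mathcal P}}
\def\cQ{{\mathcal Q}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}

\begin{document}

\title[Additive forms in few variables]{Small fractional parts of additive forms\\ in few variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

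\begin{abstract}
Let $\epsilon>0$, and let $k$ be large in terms of $\epsilon$. We prove that whenever $s\geq k^{1/3}(\log k)^4$, one has
\[
\min_{\substack{0\leq \boldsymbol{x}\leq X\\ \boldsymbol{x}\neq\boldsymbol{0}}}\|\alpha_1x_1^k+\cdots+\alpha_sx_s^k\|<X^{-1+\epsilon}
\]
for all real $\alpha_1,\ldots,\alpha_s$ and all large $X$. This exponent, which is the one conjectured for a single $k$-th power, was previously known for $s\geq k(k+1)/2$. For smaller $s$ we obtain the exponent $s^3/k$, up to logarithms. The proof rests on an entropy argument for the action of the $k$-th powers on $\R/\Z$ by multiplication.
\end{abstract}

\maketitle

\section{Introduction}

Write $\|\theta\|$ for the distance from $\theta$ to $\Z$. A problem going back to Hardy and Littlewood \cite{HL} asks for which exponents $\sigma$ one has
\begin{equation}\label{one}
\min_{1\leq x\leq X}\|\alpha x^k\|\leq X^{-\sigma+\epsilon}
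\end{equation}
for every real $\alpha$, once $X$ is large in terms of $k$ and $\epsilon$. The expected answer is $\sigma=1$ in every degree (see \cite{Ba86}). Heilbronn \cite{He} and Danicic \cite{Da} reached $\sigma=2^{1-k}$, and Zaharescu \cite{Za} reached $4/7$ for squares. For large $k$, Wooley \cite{Wo} used smooth Weyl sums to obtain an exponent asymptotic to $1/(k\log k)$, which Br\"udern and Wooley \cite{BW} refined to $1/(k(\log k+8.02113))$.

As the conjecture is far out of reach, one asks how much can be gained from further variables. Yeon \cite{Y1} showed that for a class of binary forms of large degree, the second variable nearly doubles Wooley's exponent. The proof is by reduction to additive forms, for which the general problem is to find exponents $\sigma(s,k)$ with
\begin{equation}\label{add}
\min_{\substack{0\leq \boldsymbol{x}\leq X\\ \boldsymbol{x}\neq\boldsymbol{0}}}\|\alpha_1x_1^k+\cdots+\alpha_sx_s^k\|\leq X^{-\sigma(s,k)+\epsilon}.
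\end{equation}
Cook \cite{Co} obtained $\sigma(s,k)=s2^{1-k}$ for $s\leq 2^{k-1}$. When $k\geq 6$, Baker \cite[Theorem 3]{Ba16} obtained $\sigma(s,k)=s/(k(k-1))$ for $s\leq k(k-1)$, and Yeon \cite[Theorem 1.1]{Y2} obtained $\sigma(s,k)=1$ for $s\geq k(k+1)/2$.

In each of these results, a variable contributes about as much to the exponent as is saved in one Weyl sum. Chow and Dietmann \cite{CD} have recently proved that $G(k)\ll k$ in Waring's problem, and in view of this one may expect savings of order $1/k$ to be available. Even so, the exponent in \eqref{add} would only be of order $s/k$, and one would need on the order of $k$ variables to reach the exponent $1$. The ratio $s/k$ is also what the Chevalley--Warning theorem gives for the analogous problem over $\mathbb{F}_p[t]$.

Our first theorem passes this threshold by a power of $s$.

\begin{te}\label{main}
Let $0<\epsilon<1$, let $k$ be sufficiently large in terms of $\epsilon$, and let $s\geq(\log k)^7$. Then there is a number $X_0(s,k,\epsilon)$ such that for all $X\geq X_0(s,k,\epsilon)$ and all $\alpha_1,\ldots,\alpha_s\in\R$ one has
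\[
\min_{\substack{0\leq \boldsymbol{x}\leq X\\ \boldsymbol{x}\neq\boldsymbol{0}}}\|\alpha_1x_1^k+\cdots+\alpha_sx_s^k\|<X^{-\sigma},
\]
where
\[
\sigma=\min\Bigl\{\frac{s^3}{k(\log k)^{12}},\ 1-\epsilon\Bigr\}.
\]
\end{te}

\begin{coro}\label{cor}
Let $\epsilon>0$, and let $k$ be sufficiently large in terms of $\epsilon$. If $s\geq k^{1/3}(\log k)^4$, then \eqref{add} holds with $\sigma(s,k)=1$ for all $\alpha_1,\ldots,\alpha_s\in\R$ and all $X\geq X_0(s,k,\epsilon)$.
\end{coro}

Thus, for fixed $\epsilon$ and large $k$, the $k(k+1)/2$ variables of \cite{Y2} may be replaced by $k^{1/3+o(1)}$. With so few variables, Baker's theorem gives the exponent $k^{-5/3+o(1)}$, and an exponent of order $s/k$ would be $k^{-2/3+o(1)}$.

Under a mild Diophantine hypothesis, the same number of variables gives any fixed exponent, and does so in the inhomogeneous problem.

\begin{te}\label{inhom}
Let $E\geq1$ and $0<\epsilon<1/2$. Let $k$ be sufficiently large in terms of $E$ and $\epsilon$, let $s\geq k^{1/3}(\log k)^4$, and let $X\geq X_0(s,k,E,\epsilon)$. Suppose that for $1\leq i\leq s$ there are coprime integers $a_i$ and $q_i$ with
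\[
|\alpha_i-a_i/q_i|\leq q_i^{-2}\quad\text{and}\quad X^{\epsilon k}\leq q_i\leq X^{(1-\epsilon)k}.
\]
Then for every $\beta\in\R$ one has
\[
\min_{1\leq\boldsymbol{x}\leq X}\|\alpha_1x_1^k+\cdots+\alpha_sx_s^k-\beta\|<X^{-E}.
\]
\end{te}

By Roth's theorem, the hypothesis holds with $\epsilon=1/4$ for all large $X$ when the $\alpha_i$ are irrational algebraic numbers.

These theorems concern large degrees, and they give nothing new when $s$ is bounded. In particular they do not improve \eqref{one}. We have made no effort to optimize the powers of $\log k$.

Section 2 describes the argument and fixes notation. Sections 3 and 4 prove the key lemma, which is a statement about sums of dilates of an arbitrary set of rational numbers. Theorems \ref{main} and \ref{inhom} are deduced in Sections 5 and 6. The facts about entropy that we use are collected in Appendix A.

\section{Outline of the proof}

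As usual, $e(z)=e^{2\pi iz}$. Exponential sums enter only in the last step, through the following classical lemma.

\begin{lem}\label{classical}
Let $H$ be a natural number, and let $\theta_1,\ldots,\theta_N$ be real numbers with $\|\theta_n\|\geq1/H$ for all $n$. Then
\[
\sum_{1\leq h\leq H}\Bigl|\sum_{n=1}^Ne(h\theta_n)\Bigr|\geq N/6.
\]
\end{lem}

\begin{proof}
This is \cite[Theorem 2.2]{Ba86}.
\end{proof}

Together with the large sieve and the Pl\"unnecke--Ruzsa inequality, this lemma reduces our task to one about a single coefficient $\alpha$. We must show that sums and differences of about $1/\gamma$ of the points $\alpha x^k$ meet $X^{\sigma-\varpi}$ of the arcs of length $X^{-\sigma}$, where $\varpi$ is very small and $\gamma$ is roughly $(\sigma k)^{-1/3}$.

Suppose first that some very short arc contains $X^{\gamma\sigma}$ of the points, spaced apart by at least $X^{-\sigma}$ times its length. Multiplication by a $k$-th power magnifies this cluster to any size we please. A projection argument then shows that about $1/\gamma$ magnified copies add up to a set of the required size. This step uses Kaufman's proof \cite{Ka} of Marstrand's theorem and the local entropy averages of Hochman and Shmerkin \cite{HS}. The magnification of small differences goes back to Furstenberg \cite{Fu}.

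The main work is to show that a cluster exists, either among the points or among their sums. If none does, the points form a set of dimension at most $\gamma$ at small scales. It follows that a typical point $\xi$ often has a neighbour $\xi'$ such that $\xi'-\xi$ is within about $X^{-1/\gamma}$ of a fraction $\theta$ with denominator $p^k\approx X^{\gamma\sigma}$. Such rational neighbours are the basis of Host's approach \cite{Ho} to the $\times2,\times3$ problem (see also \cite{BLMV}).

The relation between $\xi$ and $\xi'$ survives multiplication by $m^k$ for $m$ up to about $X^{1/(\gamma k)}$. We show that few fractions $\theta$ can occur, so that $m^k\theta$ carries much information about $m$. We also show that $m^k\xi$ has only about $X^{\gamma^2\sigma}$ neighbours of this kind. When $\gamma^2\sigma$ is smaller than $1/(\gamma k)$, the approximate position of $m^k\xi$ must therefore itself carry much information about $m$. But we may take $m$ to be just one of many independent multipliers, and a set of small dimension cannot record them all. This comparison is the source of the exponent $1/3$.

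We now fix notation for the rest of the paper. Let $0<\delta\leq1/10$, let $k$ be sufficiently large in terms of $\delta$, and suppose that
\begin{equation}\label{setup}
L=\log k,\qquad L^9/k\leq\sigma\leq1/\delta,\qquad \gamma=(\sigma k)^{-1/3}L^{-3/2}.
\end{equation}
In particular $k^{-1/2}\leq\gamma\leq L^{-9/2}$. The number $X$ is large in terms of $\delta$, $k$, $\sigma$ and $s$. Implicit constants may depend on these four parameters, except that those in $\asymp_\delta$ depend on $\delta$ alone. The symbol $o(1)$ denotes a quantity which tends to zero as $X\to\infty$, uniformly in all other data.

We write $\T=\R/\Z$. For $\cS\subseteq\T$, the $t$-fold sumset is $t\cS$, and $n\cdot\cS=\{nx:x\in\cS\}$. A set is $\lambda$-separated if distinct elements are at distance at least $\lambda$. We define $\nu_u(\cS)$ so that the largest $X^{-u}$-separated subset of $\cS$ has $X^{\nu_u(\cS)}$ elements. For $x\in\T$, identified with a point of $[0,1)$, we put $[x]_u=\lfloor X^ux\rfloor$. Entropy $\HH$ and mutual information $\II$ are taken with logarithms to base $X$. The labels (A1) to (A5) refer to Appendix A.

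\section{Sums of dilates}

For $\cY\subseteq\T$ and $Z\geq1$, put
\[
\cY(Z)=\{m^ky:\ y\in\cY,\ m\in\Z,\ 1\leq m\leq Z\}.
\]
The following is our key lemma.

\begin{lem}\label{key}
Let $q\leq X^k$ be a natural number, and let $\cY\subseteq q^{-1}\Z/\Z$ satisfy $|\cY|\geq X^{\sigma+\delta}$. Put $\cW=\cY(q^{1/k}X^\delta)$ and $t=\lceil101L/\gamma\rceil$. Then
\[
\nu_\sigma\bigl(t(\cW-\cW)\bigr)\geq\sigma-k^{-3}.
\]
\end{lem}

Put $\Delta_0=\sigma+k^{-2}$, and note that $\Delta_0\leq2\sigma$. For $\Delta\geq\Delta_0$, a \emph{$\kappa$-cluster of depth $\Delta$} is an $X^{-\Delta-\sigma}$-separated subset of $\T$ which has at least $X^{\kappa\sigma}$ elements and lies in a half-open arc of length $X^{-\Delta}$. Lemma \ref{key} is a consequence of two propositions.

\begin{prop}\label{proj}
Let $\gamma\leq\kappa\leq1$, let $\cZ$ be a $\kappa$-cluster of depth $\Delta$, and put $t=\lceil100L/\kappa\rceil$. Then there are natural numbers $m_1,\ldots,m_t\ll X^{(\Delta+\sigma)/k}$ such that
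\[
\nu_\sigma(m_1^k\cdot\cZ+\cdots+m_t^k\cdot\cZ)\geq\sigma-k^{-3}.
\]
\end{prop}

\begin{proof}
Put $n=k^9$, $D=k^4$ and $R=\lceil X^{\sigma/n}\rceil$. For $j\in\Z$, a cell of level $j$ is an interval $[cR^{-j},(c+1)R^{-j})$ with $c\in\Z$. Translating $\cZ$ does not affect the conclusion, so we may regard $X^\Delta\cdot\cZ$ as a subset of $[0,1)$. Its points lie in distinct cells of level $n$.

We begin with a standard regularization (compare \cite{Bo10}). For $j=n,\ldots,1$ in turn, sort the occupied cells of level $j-1$ dyadically by their number of occupied subcells of level $j$. Keep the class that holds the most points, and discard subcells so that all cells in this class have equally many. Each step loses a factor $O(\log R)$. We obtain a set $\cZ_0\subseteq X^\Delta\cdot\cZ$ such that every occupied cell of level $j-1$ has exactly $R^{b_j}$ occupied subcells of level $j$. Here $0\leq b_j\leq1$, we have $b_j=0$ unless $1\leq j\leq n$, and
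\[
b_1+\cdots+b_n\geq\kappa n/2.
\]

Next, choose $f_1,\ldots,f_t$ independently and uniformly from $\{1-n,\ldots,n\}$. For $1\leq j\leq n$, the mean of $b_{j+f_i}$ is at least $\kappa/4$. Since $\exp(-b)\leq1-b/2$ for $0\leq b\leq1$, Markov's inequality gives
\[
\PP(b_{j+f_1}+\cdots+b_{j+f_t}<1)\leq3(1-\kappa/8)^t<1/n.
\]
We may therefore fix $f_1,\ldots,f_t$ so that
\begin{equation}\label{cover}
b_{j+f_1}+\cdots+b_{j+f_t}\geq1\qquad(1\leq j\leq n).
\end{equation}

Let $\zeta_i$ be uniform on the points of $R^{f_i}\cdot\cZ_0$ that lie in one fixed occupied cell of level $0$. Put $M_i=(X^\Delta R^{f_i})^{1/k}$, and let $m_i$ be uniform on the integers in $[M_i,2M_i]$. All these variables are taken to be independent. We have $X^{1/k^3}\ll M_i\ll X^{(\Delta+\sigma)/k}$, so that $M_i\geq R^D$. Hence $\lambda_i=(m_i/M_i)^k$ lies in $[1,2^k]$, and for every interval $I$ one has
\begin{equation}\label{lambda}
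\PP(\lambda_i\in I)\ll|I|+R^{-D}.
\end{equation}
Put $\Sigma=\lambda_1\zeta_1+\cdots+\lambda_t\zeta_t$. For fixed $\boldsymbol m$, the values of $\Sigma$ lie in an interval of length $O(1)$, and modulo $1$ they belong to $m_1^k\cdot\cZ+\cdots+m_t^k\cdot\cZ$.

Fix $j$ with $0\leq j\leq n-D$, and let $C$ be the list of the cells of level $j$ containing $\zeta_1,\ldots,\zeta_t$. Let $\boldsymbol\zeta'$ be a copy of $\boldsymbol\zeta$ that is conditionally independent of it given $C$, and is independent of $\boldsymbol m$. Put $\Sigma'=\sum\lambda_i\zeta_i'$ and $d=\max_i|\zeta_i-\zeta_i'|$, so that $d<R^{-j}$. For $0\leq h\leq D$, it follows from \eqref{cover} that
\[
\PP(d\leq R^{-j-h})\leq3^t\prod_{i=1}^t\prod_{l=j+1}^{j+h}R^{-b_{l+f_i}}\ll R^{-h}.
\]
If $\boldsymbol\zeta$ and $\boldsymbol\zeta'$ are fixed with $d>R^{-j-h-1}$, then by \eqref{lambda} the probability that $|\Sigma-\Sigma'|\leq R^{-j-D}$ is $O(R^{h+1-D})$. Splitting according to the size of $d$, we find that
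\[
\PP(|\Sigma-\Sigma'|\leq R^{-j-D})\ll R^{1-D}.
\]
Once $\boldsymbol m$ and $C$ are known, $\lfloor R^j\Sigma\rfloor$ has $O(1)$ possible values. By (A1) and (A3), therefore,
\begin{align*}
\HH\bigl(\lfloor R^{j+D}\Sigma\rfloor\bigm|\boldsymbol m,\lfloor R^j\Sigma\rfloor\bigr)
&\geq\HH\bigl(\lfloor R^{j+D}\Sigma\rfloor\bigm|\boldsymbol m,C\bigr)-o(1)\\
&\geq(D-1)\sigma/n-o(1).
\end{align*}
Summing over $j=0,D,\ldots,n-D$ gives $\HH(\lfloor R^n\Sigma\rfloor\mid\boldsymbol m)\geq\sigma-\sigma/D-o(1)$. So for some $\boldsymbol m$, the values of $\Sigma$ meet at least $X^{\sigma-\sigma/D-o(1)}$ cells of level $n$. As $R^n\asymp X^\sigma$ and $\sigma/D<k^{-3}$, the proposition follows.
\end{proof}

\begin{prop}\label{exist}
Let $q$ and $\cY$ be as in Lemma \ref{key}, and put $\cY_1=\cY(X^{\delta/2})$. Then for some natural number $T\leq1/\gamma$, the set $T(\cY_1-\cY_1)$ contains a $T\gamma$-cluster.
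\end{prop}

We prove Proposition \ref{exist} in the next section.

\begin{proof}[Proof of Lemma \ref{key}]
Let $\cZ$ be the cluster given by Proposition \ref{exist}, and let $\Delta$ be its depth. Since $\cZ$ contains two points of $q^{-1}\Z/\Z$, one has $X^\Delta\leq q$. Apply Proposition \ref{proj} with $\kappa=T\gamma$. The resulting integers satisfy $m_i\leq q^{1/k}X^{\delta/2}$, and so $m_i^k\cdot\cZ\subseteq T(\cW-\cW)$. It remains to observe that $T\lceil100L/(T\gamma)\rceil\leq101L/\gamma$ and that $0\in\cW-\cW$.
\end{proof}

\section{The existence of clusters}

We first bound the number of rational neighbours that a point can have in a small set. For $z\in\T$ and $\cB\subseteq\T$, let $N_Q(z;\cB,\lambda)$ be the number of $\theta\in Q^{-1}\Z/\Z$ such that $z+\theta$ is within distance $\lambda$ of a point of $\cB$. The next lemma is a variant of the Loomis--Whitney inequality.

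\begin{lem}\label{peel}
Fix $u$ and $v$ with $u\geq4v>0$. Let $\cS\subseteq\T$ be finite and non-empty, and let $\cQ$ be a set of at most $\log X$ pairwise coprime natural numbers, each of size $O(X^v)$. Then there are sets $\cS_Q\subseteq\cS$, for $Q\in\cQ$, with the following properties.
\begin{itemize}
\item[(i)] Each element of $\cS$ lies in $\cS_Q$ for all but $O(1)$ of the $Q\in\cQ$.
\item[(ii)] For all $Q\in\cQ$ and $z\in\T$, one has $N_Q(z;\cS_Q,2X^{-u})\leq X^{2v\nu_u(\cS)/u+o(1)}$.
\end{itemize}
\end{lem}

\begin{proof}
Put $h=\lceil u/(2v)\rceil$ and $K=X^{\nu_u(\cS)/h}$, and note that $hv\leq3u/4$. Fix distinct $Q_1,\ldots,Q_h\in\cQ$. We claim that every non-empty $\cB\subseteq\cS$ contains a point $x$ such that $N_{Q_l}(x;\cB,4X^{-u})\leq K$ for some $l$.

Suppose not. Start from any $x_0\in\cB$, and for $l=1,\ldots,h$ choose $\theta_l\in Q_l^{-1}\Z/\Z$ and a point $x_l\in\cB$ within $4X^{-u}$ of $x_{l-1}+\theta_l$. More than $K^h$ sequences $(\theta_1,\ldots,\theta_h)$ arise. By coprimality their sums are distinct, and so are at mutual distance at least $(Q_1\cdots Q_h)^{-1}\gg X^{-3u/4}$. The corresponding points $x_h$ are thus $X^{-u}$-separated, contrary to the definition of $K$. This proves the claim.

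Now remove the points of $\cS$ one at a time, applying the claim at each stage to the set that remains, and give each point the label $Q_l$ supplied by the claim. Let $\cB_l$ be the set of points labelled $Q_l$. Given $z\in\T$, consider the points of $\cB_l$ within $2X^{-u}$ of $z+Q_l^{-1}\Z$. If there are any, let $x$ be the first of them to be removed. The others were still present at that stage, and they lie within $4X^{-u}$ of $x+Q_l^{-1}\Z$. Hence $N_{Q_l}(z;\cB_l,2X^{-u})\leq K$.

Carry out this labelling for each $h$-element subset of $\cQ$, and let $\cS_Q$ consist of the points that receive the label $Q$ at least once. No point can be missing from $h$ of the sets $\cS_Q$, which proves (i). There are at most $(\log X)^h$ labellings, which proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist}]
We may assume that $|\cY|=\lceil X^{\sigma+\delta}\rceil$. Put $\cY_0=\cY(X^{\delta/3})$ and $A=\sigma+2\delta$, so that $|\cY_0|\leq X^A$. We suppose that the conclusion is false, and derive a contradiction in five steps.

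The argument uses the parameters
\begin{gather*}
\rho=\frac{\delta}{100AL},\qquad J_0=\frac{\delta}{4\gamma},\qquad J_1=2k\gamma\sigma,\qquad\mu=\frac{J_0}{2k},\\
T_0=\Bigl\lfloor\frac{\rho}{64\gamma}\Bigr\rfloor,\qquad w=\frac{40\sigma}{\rho T_0},\qquad T_1=\Bigl\lceil\frac{64A}{\delta\rho}\Bigr\rceil,\qquad u_0=\frac{J_0}{4T_1}.
\end{gather*}
Their orders of magnitude are
\[
\rho^{-1}\asymp_\delta T_1\asymp_\delta L,\quad T_0\asymp_\delta u_0\asymp_\delta\frac1{\gamma L},\quad w\asymp_\delta\gamma\sigma L^2,\quad\mu\asymp_\delta\frac1{\gamma k}.
\]
Since $k$ is large, it follows from \eqref{setup} that
\begin{equation}\label{easy}
\begin{gathered}
\max\{w,\mu\}\leq\delta/16,\qquad u_0\geq1,\qquad 1\leq T_0,T_1\leq1/\gamma,\\
2T_0w\leq J_0\leq J_1\leq k^{3/4}.
\end{gathered}
\end{equation}
Moreover $\rho w/\mu\asymp_\delta(\sigma k)^{1/3}L^{-2}\geq L$ and $w/(u_0\rho\mu)\asymp_\delta\gamma^3\sigma kL^4=L^{-1/2}$. Hence
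\begin{equation}\label{crucial}
\rho w\geq6\mu\qquad\text{and}\qquad 2Aw/u_0\leq\rho\mu/4.
\end{equation}

\medskip
\emph{Step 1. Two consequences of the absence of clusters.}
Let $1\leq T\leq1/\gamma$ and $\Delta\geq\Delta_0$. By assumption, the part of $T(\cY_1-\cY_1)$ in a half-open arc of length $X^{-\Delta}$ is covered by $O(X^{T\gamma\sigma})$ half-open arcs of length $X^{-\Delta-\sigma}$. Starting from $O(X^{\Delta_0})$ arcs that cover $\T$, and refining at most $u/\sigma$ times, we obtain
\begin{equation}\label{dim}
\nu_u\bigl(T(\cY_1-\cY_1)\bigr)\leq\Delta_0+T\gamma u+o(1)\qquad(0\leq u\leq k).
\end{equation}
The same bound holds for $T\cY_0$, a translate of which lies in $T(\cY_1-\cY_1)$.

We claim also that
\begin{equation}\label{sep}
\cY_0\ \text{is}\ X^{-J_1}\text{-separated}.
\end{equation}
Otherwise $\cY_0-\cY_0$ contains a point $\omega$ with $0<\omega<X^{-J_1}$. Put $N=\lceil X^{\gamma\sigma}\rceil$, and define $\Delta$ by $X^{-\Delta}=(2N)^k\omega$. Then $\Delta\geq k\gamma\sigma-o(1)\geq\Delta_0$. The points $m^k\omega$ with $N\leq m<2N$ lie in $[0,X^{-\Delta})$, and the gaps between them are at least $N^{k-1}\omega\geq X^{-\Delta-\sigma}$. Since $2N\leq X^{\delta/6}$, they form a $\gamma$-cluster in $\cY_1-\cY_1$, which we have excluded.

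\medskip
\emph{Step 2. Multiplication by $p^k$ loses entropy.}
Let $\cM$ be the set of primes in $(X^\mu,2X^\mu]$ not dividing $q$, so that $|\cM|=X^{\mu-o(1)}$. Let $\cP$ be a set of $\lfloor\log X\rfloor$ primes in $(X^{w/k},2X^{w/k}]$ not dividing $q$. These sets are disjoint, because $w<k\mu$. Put
\[
r=\lfloor\delta/(8\mu)\rfloor\qquad\text{and}\qquad U=\lfloor\delta k/(8w)\rfloor.
\]
Choose $\eta\in\cY$, $n_1,\ldots,n_r\in\cM$, $p,p_1,\ldots,p_U\in\cP$ and $\tau\in\{0,\ldots,U-1\}$ uniformly and independently. Write
\[
\xi=(n_1\cdots n_{r-1}p_1\cdots p_\tau)^k\eta,\qquad m=n_r,\qquad Q=p^k.
\]
The points $\xi$, $m^k\xi$ and $Q\xi$ all lie in $\cY_0$. By (A1), conditioning on $p$ or on $\tau$ changes any entropy by $o(1)$.

Put $F(u)=\HH([\xi]_u)$. By \eqref{dim}, one has $F(J_0)\leq\sigma+\delta/2$. If $u\geq J_1$, then $[\xi]_u$ determines $\xi$ by \eqref{sep}. As the multipliers are coprime to $q$, we then have $F(u)\geq\HH(\eta)\geq\sigma+\delta$. The sum of $w/J$ over the numbers $J=J_0,J_0+w,J_0+2w,\ldots$ not exceeding $J_1$ is at most $2L$. We may therefore fix one such $J$ with
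\begin{equation}\label{incr}
F(J+w)-F(J)\geq\frac{\delta w}{5LJ}=\frac{20\rho Aw}{J}.
\end{equation}

The law of $Q\xi$ is obtained from that of $\xi$ by letting $\tau$ range over $\{1,\ldots,U\}$ instead. After conditioning on $\tau$, the entropies of $[Q\xi]_J$ and $[\xi]_J$ are averages of $U$ numbers in $[0,A]$, of which $U-1$ are common to both. Thus
\begin{equation}\label{stat}
\HH([Q\xi]_J)\leq F(J)+A/U+o(1).
\end{equation}
Here $A/U\leq16Aw/(\delta k)\leq\rho Aw/J$, since $J\leq k^{3/4}$. Regard $\xi$ as a point of $[0,1)$. For given $p$, each of $[\xi]_{J+w}$ and the pair $(\lfloor Q\xi\rfloor,[Q\xi]_J)$ determines the other up to $O(1)$ possibilities. We conclude from \eqref{incr} and \eqref{stat} that
\begin{equation}\label{loss}
\HH\bigl(\lfloor Q\xi\rfloor\bigm|p,[Q\xi]_J\bigr)\geq18\rho Aw/J.
\end{equation}

\medskip
\emph{Step 3. Neighbours with large denominators.}
Let $\xi'$ be a conditionally independent copy of $\xi$ given $p$ and $[Q\xi]_J$, chosen so that $(\xi,\xi',p)$ is independent of $m$. Then $(\xi',p)$ has the same law as $(\xi,p)$. In particular, $\xi'$ is independent of $p$. Put
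\[
\theta=(\lfloor Q\xi'\rfloor-\lfloor Q\xi\rfloor)/Q\in Q^{-1}\Z/\Z.
\]
Since $[Q\xi']_J=[Q\xi]_J$, one has
\begin{equation}\label{near}
\|\xi'-\xi-\theta\|\leq X^{-J}.
\end{equation}
Furthermore, $\HH(\theta\mid\xi,p)$ is equal to the left hand side of \eqref{loss}. Put $i_0=\lceil\rho k\rceil\leq2\rho k$, and let $\cG$ be the event that $\theta\notin p^{-i_0}\Z/\Z$. We claim that
\begin{equation}\label{good}
\PP(\cG)\geq3\rho.
\end{equation}

Apply Lemma \ref{peel} twice with $\cS=\cY_0$ and $u=J$: once to the $k$-th powers of the primes in $\cP$, with $v=w$, and once to their $i_0$-th powers, with $v=2\rho w$. Since $\xi'$ is independent of $p$, part (i) shows that $\xi'$ lies in both $\cS_{p^k}$ and $\cS_{p^{i_0}}$ with probability $1-o(1)$. When it does, part (ii) and \eqref{near} confine $\theta$ to a list of length $X^{2Aw/J+o(1)}$ determined by $\xi$ and $p$. If in addition $\cG$ fails, they confine $\theta$ to a list of length $X^{4\rho Aw/J+o(1)}$. In all cases $\theta$ has at most $Q\ll X^w$ values. By (A2), therefore,
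\[
\HH(\theta\mid\xi,p)\leq\bigl(2\PP(\cG)+4\rho\bigr)Aw/J+o(1).
\]
Comparison with \eqref{loss} gives \eqref{good}.

\medskip
\emph{Step 4. A lower bound for $\II(m;m^k\theta)$.}
For $\ell\in\cP$, let $\Theta_\ell$ be the set of points of $\ell^{-k}\Z/\Z$ within $X^{-J_0}$ of $\cY_0-\cY_0$. By \eqref{near}, we always have $\theta\in\Theta_p$. We claim that
\begin{equation}\label{few}
|\Theta_\ell|\leq X^{\rho w/8}
\end{equation}
for all $\ell\in\cP$, with fewer than $T_0$ exceptions.

Suppose that \eqref{few} fails for $T_0$ primes. The sums formed by taking one element from each of the corresponding sets $\Theta_\ell$ are distinct, and are at mutual distance $\gg X^{-T_0w}$. There are more than $X^{T_0\rho w/8}=X^{5\sigma}$ of them, and each is within $T_0X^{-J_0}$ of $T_0(\cY_0-\cY_0)$. Since $J_0\geq2T_0w$, we deduce from \eqref{dim} that
\[
5\sigma\leq\nu_{2T_0w}\bigl(T_0(\cY_0-\cY_0)\bigr)\leq\Delta_0+2T_0^2\gamma w+o(1)\leq2\sigma+\tfrac54\sigma+o(1),
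\]
which is absurd. This proves the claim.

Now condition on $\cG$ and on a value of $p$ satisfying \eqref{few}. The variables $m$ and $\theta$ remain independent, and $\HH(\theta)\leq\rho w/8$. Put $h=\lfloor\rho w/(2\mu)\rfloor$, so that $h\geq\rho w/(3\mu)$ by \eqref{crucial}. Let $m_1,\ldots,m_h$ be independent copies of $m$, independent of $\theta$, and put $\Pi=m_1\cdots m_h$.

The denominator of $\theta$ is a multiple of $p^{i_0}$. So $\theta$ and $\Pi^k\theta$ together determine $\Pi^k$ modulo $p^{i_0}$. The group of units modulo $p^{i_0}$ is cyclic, and $\Pi\ll X^{\rho w/2}$ is smaller than $p^{i_0}$. Thus they determine $\Pi$ up to $k$ possibilities, and $(m_1,\ldots,m_h)$ up to $k\,h!$ possibilities. It follows that $\HH(\Pi^k\theta)\geq h\mu-o(1)$. By (A5), in the conditioned space one has
\[
\II(m;m^k\theta)\geq\frac{\HH(\Pi^k\theta)-\HH(\theta)}{h}\geq\mu-\frac{3\mu}{8}-o(1)\geq\frac{\mu}{2}.
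\]

The event that $\cG$ holds and $p$ satisfies \eqref{few} has probability at least $2\rho$, by \eqref{good}. Hence $\II(m;m^k\theta\mid p,1_{\cG})\geq\rho\mu$. Returning to the original probability space, we obtain from (A1) that
\begin{equation}\label{lower}
\II(m;m^k\theta)\geq\rho\mu-o(1).
\end{equation}

\medskip
\emph{Step 5. An upper bound for $\II(m;m^k\theta)$.}
Put $y=m^k\xi$, and note that $y$ is a symmetric function of $n_1,\ldots,n_r$. Let $y_1,\ldots,y_{T_1}$ be independent copies of $y$, independent of all the preceding variables. By \eqref{dim}, for $1\leq T\leq T_1$ one has
\begin{equation}\label{small}
\nu_{u_0}(T\cY_0)\leq\Delta_0+\delta/16+o(1)\leq A-\delta.
\end{equation}
In particular $\HH([y_1+\cdots+y_{T_1}]_{u_0})\leq A$. So there is an integer $T$ with $0\leq T<T_1$ such that, on writing
\[
B=y_1+\cdots+y_T\qquad\text{and}\qquad z=[y+B]_{u_0},
\]
one has $\HH(z)\leq\HH([B]_{u_0})+A/T_1$. For given $y$, each of $z$ and $[B]_{u_0}$ determines the other up to $O(1)$ possibilities. Therefore
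\[
\II(n_1,\ldots,n_r;z)\leq\II(y;z)\leq A/T_1+o(1).
\]
The quantities $\II(n_i;z)$ are all equal, by symmetry. Since $r\geq\delta/(16\mu)$, it follows from (A4) that
\begin{equation}\label{hide}
\II(m;z)\leq A/(rT_1)+o(1)\leq\rho\mu/4+o(1).
\end{equation}

Apply Lemma \ref{peel} with $\cS=(T+1)\cY_0$, $u=u_0$ and $v=w$ to the $k$-th powers of the primes in $\cP$. The point $m^k\xi'+B$ belongs to $\cS$ and is independent of $p$. So it belongs to $\cS_Q$ with probability $1-o(1)$. By \eqref{near}, its distance from $y+B+m^k\theta$ is at most
\[
(2X^\mu)^kX^{-J}\leq2^kX^{-J_0/2}\leq X^{-u_0}.
\]
Its distance from $zX^{-u_0}+m^k\theta$ is thus at most $2X^{-u_0}$. By part (ii) of the lemma and \eqref{small}, with probability $1-o(1)$ the fraction $m^k\theta$ lies in a list of length $X^{2Aw/u_0+o(1)}$ determined by $z$ and $p$. Using (A1), (A2) and \eqref{crucial}, we find that
\[
\HH(m^k\theta\mid z)\leq2Aw/u_0+o(1)\leq\rho\mu/4+o(1).
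\]
Together with \eqref{hide}, this gives
\[
\II(m;m^k\theta)\leq\II(m;z)+\HH(m^k\theta\mid z)\leq\rho\mu/2+o(1).
\]
This contradicts \eqref{lower}, and the proof is complete.
\end{proof}

\section{Proof of Theorem \ref{main}}

For $\alpha\in\R$, let $\cX(\alpha)=\{\alpha x^k:1\leq x\leq X\}\subseteq\T$. In this section $t=\lceil L^{5/4}/\gamma\rceil$. We say that $\alpha$ is \emph{well spread} if
\[
\nu_\sigma\bigl(t(\cX(\alpha)-\cX(\alpha))\bigr)\geq\sigma-2k^{-3}.
\]
We first show that this property suffices for our purposes.

\begin{prop}\label{hit}
Let $s\geq20(\sigma k)^{1/3}L^{15/4}$. Suppose that $\alpha_1,\ldots,\alpha_{s-1}$ are well spread, and that
\begin{equation}\label{minor}
\|d\alpha_s\|>X^{\delta-k}\qquad(1\leq d\leq2X^{\sigma+\delta}).
\end{equation}
Then for every $\beta\in\R$ one has
\[
\min_{1\leq\boldsymbol x\leq X}\|\alpha_1x_1^k+\cdots+\alpha_sx_s^k-\beta\|<X^{-\sigma}.
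\]
\end{prop}

\begin{proof}
Put $H=\lfloor X^\sigma\rfloor+1$ and $l=\lceil8tL\rceil$, so that $2l+1\leq s$. Let $\cA_i\subseteq\Z/H\Z$ be the set of residues $\lfloor H\theta\rfloor$ with $\theta\in\cX(\alpha_i)$. Every point of $t(\cX(\alpha_i)-\cX(\alpha_i))$ is within $t/H$ of $c/H$ for some $c\in t(\cA_i-\cA_i)$. Hence
\[
|t(\cA_i-\cA_i)|\geq K\quad(1\leq i<s),\qquad\text{where }K=X^{\sigma-3k^{-3}}.
\]

The Pl\"unnecke--Ruzsa inequality (see \cite{Pe}) states that if $\cA$ and $\cB$ are finite non-empty subsets of an abelian group with $|\cB+\cA|\leq C|\cB|$, then $|t(\cA-\cA)|\leq C^{2t}|\cB|$. For every non-empty $\cB\subseteq\Z/H\Z$ and every $i<s$, it follows that
\[
K/|\cB+\cA_i|\leq(K/|\cB|)^{1-1/(2t)}.
\]
Iterating from $\cB=\{0\}$, and noting that $(1-1/(2t))^l\leq k^{-4}$, we obtain
\[
|\cA_1+\cdots+\cA_l|\geq K^{1-k^{-4}}\geq X^{\sigma-4k^{-3}}.
\]
Thus $\cX(\alpha_1)+\cdots+\cX(\alpha_l)$ has a $1/H$-separated subset $\cU$ with $|\cU|\gg X^{\sigma-4k^{-3}}$. In the same way, $\cX(\alpha_{l+1})+\cdots+\cX(\alpha_{2l})$ has such a subset $\cV$. We set $x_i=1$ for $2l<i<s$, and absorb these terms into $\beta$.

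Write $f(\alpha)=\sum_{1\leq x\leq X}e(\alpha x^k)$. If the conclusion fails, then Lemma \ref{classical} gives
\[
\sum_{1\leq h\leq H}\Bigl|\sum_{u\in\cU}e(hu)\Bigr|\Bigl|\sum_{v\in\cV}e(hv)\Bigr|\,|f(h\alpha_s)|\gg|\cU||\cV|X.
\]
The dual form of the large sieve inequality \cite{Mo} shows that
\[
\sum_{1\leq h\leq H}\Bigl|\sum_{u\in\cU}e(hu)\Bigr|^2\leq2H|\cU|,
\]
and likewise for $\cV$. By Cauchy's inequality, there is a natural number $h\leq H$ with
\begin{equation}\label{big}
|f(h\alpha_s)|\gg XH^{-1}(|\cU||\cV|)^{1/2}\gg X^{1-4k^{-3}}.
\end{equation}

By Dirichlet's theorem, there are coprime $a$ and $q$ with $1\leq q\leq X^{k-\delta}$ and $|qh\alpha_s-a|\leq X^{\delta-k}$. It follows from \eqref{minor} that $q>X^\delta$. Weyl's inequality, in the form supplied by Vinogradov's mean value theorem \cite[Theorem 5]{Bo17}, states that if $(a,q)=1$ and $|\alpha-a/q|\leq q^{-2}$, then
\[
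f(\alpha)\ll X^{1+o(1)}(q^{-1}+X^{-1}+qX^{-k})^{1/(k(k-1))}.
\]
Hence $f(h\alpha_s)\ll X^{1-\delta/k^2}$. As $k>4/\delta$, this contradicts \eqref{big}.
\end{proof}

We next use Lemma \ref{key} to supply well spread coefficients.

\begin{lem}\label{spread}
Let $(a,q)=1$. Then $\alpha$ is well spread in each of the following cases:
\begin{itemize}
\item[(i)] $X^{4\delta k}\leq q\leq X^{(1-4\delta)k}$ and $|\alpha-a/q|\leq q^{-2}$;
\item[(ii)] $\sigma\leq1-9\delta$, $X^{\sigma+2\delta}\leq q\leq X^{4\delta k}$ and $|q\alpha-a|\leq X^{-(1-4\delta)k}$.
\end{itemize}
\end{lem}

\begin{proof}
In case (i), put $g=\lceil4\delta^{-2}\rceil$. Let $R_g(P)$ be the number of integers that are sums of $g$ $k$-th powers of natural numbers not exceeding $P$. The $k$-th powers of the integers in $(P/2,P]$ differ by more than $(P/2)^{k-1}$. This gives the classical diminishing ranges bound $R_g(P)\gg PR_{g-1}(cP^{1-1/k})$, for a suitable $c>0$. Since $k\geq2g$, iteration yields $R_g(P)\gg P^{g/2}$.

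Let $\cY$ consist of the points $an/q$, where $n$ is counted by $R_g(X^\delta)$. These integers $n$ are smaller than $q$, so $|\cY|\gg X^{2/\delta}$, and hence $|\cY|\geq X^{\sigma+\delta}$. Each element of $\cW=\cY(q^{1/k}X^\delta)$ is a sum of $g$ points $ax^k/q$ with $1\leq x\leq q^{1/k}X^{2\delta}$. For such $x$ one has
\begin{equation}\label{err}
x\leq X\qquad\text{and}\qquad|\alpha-a/q|x^k\leq X^{-2\delta k}.
\end{equation}

In case (ii), put $g=1$, and let $\cY$ consist of the points $an^k/q$ with $1\leq n\leq X^{\sigma+2\delta}$ and $(n,q)=1$. There are $X^{\sigma+2\delta-o(1)}$ such $n$, and they are distinct modulo $q$. A unit modulo $q$ has at most $2k^{\omega(q)}=X^{o(1)}$ $k$-th roots, where $\omega(q)$ counts the primes dividing $q$. So again $|\cY|\geq X^{\sigma+\delta}$. Each element of $\cW=\cY(q^{1/k}X^\delta)$ has the form $ax^k/q$ with $1\leq x\leq q^{1/k}X^{\sigma+3\delta}$, and \eqref{err} holds because $\sigma\leq1-9\delta$.

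In both cases, put $t'=\lceil101L/\gamma\rceil$, so that $gt'\leq t$. By \eqref{err}, every point of $t'(\cW-\cW)$ is within $X^{-\sigma}$ of a point of $t(\cX(\alpha)-\cX(\alpha))$. The conclusion now follows from Lemma \ref{key}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $\delta=\epsilon/10$, and let $\sigma$ be as in the theorem. Since $s\geq L^7$, the conditions \eqref{setup} hold. We also have $\sigma\leq1-9\delta$ and
\[
s\geq(\sigma k)^{1/3}L^4\geq20(\sigma k)^{1/3}L^{15/4}.
\]

Suppose that $\|d\alpha_i\|\leq X^{-(1-4\delta)k}$ for some $i$ and some natural number $d\leq X^{\sigma+2\delta}$. Then
\[
\|\alpha_id^k\|\leq d^{k-1}\|d\alpha_i\|\leq X^{-3\delta k}<X^{-\sigma},
\]
and it suffices to take $x_i=d$ and the other variables zero. We may therefore assume that
\begin{equation}\label{nomajor}
\|d\alpha_i\|>X^{-(1-4\delta)k}\qquad(1\leq i\leq s,\ 1\leq d\leq X^{\sigma+2\delta}).
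\end{equation}
In particular, \eqref{minor} holds.

For each $i$, Dirichlet's theorem gives coprime $a$ and $q$ with $1\leq q\leq X^{(1-4\delta)k}$ and $|q\alpha_i-a|\leq X^{-(1-4\delta)k}$. By \eqref{nomajor}, one has $q>X^{\sigma+2\delta}$. So one of the two cases of Lemma \ref{spread} applies, and $\alpha_i$ is well spread. The theorem follows from Proposition \ref{hit} with $\beta=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume that $\epsilon<1$. When $s\geq k^{1/3}(\log k)^4$, the exponent in Theorem \ref{main} is $1-\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{inhom}}

Take $\sigma=E$ and $\delta=\min\{\epsilon/4,1/E,1/10\}$. Since $k$ is large in terms of $E$ and $\epsilon$, the conditions \eqref{setup} hold, and
\[
s\geq k^{1/3}L^4\geq20(\sigma k)^{1/3}L^{15/4}.
\]
Each $\alpha_i$ is well spread, by case (i) of Lemma \ref{spread}. If $1\leq d\leq2X^{\sigma+\delta}$, then $d\leq q_s/2$, and so
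\[
\|d\alpha_s\|\geq\frac1{q_s}-\frac{d}{q_s^2}\geq\frac1{2q_s}>X^{\delta-k}.
\]
Thus \eqref{minor} holds, and Proposition \ref{hit} completes the proof. \qed

\section*{Appendix A. Entropy estimates used in Sections 3 and 4}

All random variables take finitely many values. We write
\[
\HH(\xi)=-\sum_x\PP(\xi=x)\log_X\PP(\xi=x),
\]
and $\HH(\xi\mid\omega)=\HH(\xi,\omega)-\HH(\omega)$, and $\II(\xi;\omega)=\HH(\xi)-\HH(\xi\mid\omega)$. We take for granted the chain rule, the data processing inequality, the fact that conditioning does not increase entropy, and the bound $\HH(\xi)\leq c$ for a variable with at most $X^c$ values. The following standard consequences are used above. The last is a form of an inequality of Kaimanovich and Vershik \cite{KV}.

\begin{itemize}
\item[(A1)] Suppose that $\omega'$ has $X^{o(1)}$ possible values for each value of $\omega$. Then conditioning on $(\omega,\omega')$ in place of $\omega$ changes any entropy or mutual information by $o(1)$, and $\HH(\omega')\leq\HH(\omega)+o(1)$.

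\item[(A2)] Let $O(1)$ events $\mathcal E_j$ partition the probability space. Suppose that on $\mathcal E_j$ the variable $\xi$ lies in a set of at most $X^{c_j}$ elements determined by $\omega$. Then $\HH(\xi\mid\omega)\leq\sum_j\PP(\mathcal E_j)c_j+o(1)$.

\item[(A3)] If $\xi'$ is a conditionally independent copy of $\xi$ given $\omega$, then $\HH(\xi\mid\omega)\geq-\log_X\PP(\xi=\xi')$.

\item[(A4)] If $n_1,\ldots,n_r$ are independent, then $\sum_i\II(n_i;z)\leq\II(n_1,\ldots,n_r;z)$.

\item[(A5)] Let $\theta$ take values in $Q^{-1}\Z/\Z$, where $Q$ is fixed. Let $m_1,\ldots,m_h$ be identically distributed integers coprime to $Q$, and suppose that $\theta,m_1,\ldots,m_h$ are independent. Then
\[
\HH\bigl((m_1\cdots m_h)^k\theta\bigr)-\HH(\theta)\leq h\,\II(m_1;m_1^k\theta).
\]
\end{itemize}

\begin{proof}[Proof of (A1) and (A2)]
Each change in (A1) is at most $\HH(\omega'\mid\omega)=o(1)$, by the chain rule. For (A2), condition also on the index $j$ of the event that occurs, and use (A1).
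\end{proof}

\begin{proof}[Proof of (A3)]
Let $P(x\mid\omega)$ denote the conditional probability that $\xi=x$. Then $\HH(\xi\mid\omega)$ is the mean of $-\log_XP(\xi\mid\omega)$, while $\PP(\xi=\xi')$ is the mean of $P(\xi\mid\omega)$. Now apply Jensen's inequality.
\end{proof}

\begin{proof}[Proof of (A4)]
One has $\HH(n_1,\ldots,n_r)=\sum_i\HH(n_i)$ and $\HH(n_1,\ldots,n_r\mid z)\leq\sum_i\HH(n_i\mid z)$.
\end{proof}

\begin{proof}[Proof of (A5)]
Put $\theta_i=(m_1\cdots m_i)^k\theta$. Multiplication by $m_i^k$ permutes $Q^{-1}\Z/\Z$, so $\HH(\theta_i)-\HH(\theta_{i-1})=\II(m_i;\theta_i)$. The variable $\theta_i$ is obtained from $m_i^k\theta$ on multiplying by a factor independent of $m_i$ and $\theta$. By the data processing inequality, $\II(m_i;\theta_i)\leq\II(m_i;m_i^k\theta)$. Summing over $i$ gives the result.
\end{proof}

\end{document}
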